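\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\p}{\partial}

\title[Convergence for nef normal bundles]{Formal principle with convergence for submanifolds with nef normal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a compact K\"ahler submanifold with nef normal bundle in a complex manifold $X$. We show that $A$ satisfies the formal principle with convergence, unless it lies in a submanifold of smaller dimension than $X$ whose normal bundle is numerically flat along $A$. More precisely, there is a smallest formal submanifold containing $A$ with numerically flat normal bundle along $A$. It is convergent, and every formal map converges on it. No deformation of $A$ is required. The proof uses plurisubharmonic functions on weighted normal bundles. As applications, we show that convergence is the generic behavior for curves of any genus with nef normal bundles of positive degree, and we determine the free rational curves in threefolds along which all formal maps converge.
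\end{abstract}

\maketitle

\section{Introduction}

Throughout, $A$ is a connected compact complex submanifold of positive dimension in a complex manifold $X$. Its $k$-th order neighborhood is $(A/X)_k$ and its formal neighborhood is $(A/X)_\infty$.

\begin{definition}\label{d.FP}
A {\em formal map} along $A$ is a morphism from $(A/X)_\infty$ to a complex manifold. A {\em formal submanifold} is a smooth closed formal subspace of $(A/X)_\infty$ containing $A$. They are {\em convergent} if they come from a holomorphic map, respectively a submanifold, in a neighborhood of $A$.
\begin{itemize}
\item[(i)] We say that $A\subset X$ has the {\em convergence property} if every formal map along $A$ is convergent.
\item[(ii)] Following \cite{Hw24}, we say that $A \subset X$ satisfies the {\em formal principle with convergence} if every formal isomorphism $(A/X)_\infty\to(\widetilde A/\widetilde X)_\infty$ comes from a biholomorphic map of neighborhoods.
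\end{itemize}
\end{definition}

Property (i) implies (ii), and (ii) implies Grauert's formal principle, which says that $(A/X)_\infty$ determines the germ of $X$ along $A$. Even the latter can fail, as Arnold \cite{Ar} discovered.

Two kinds of hypotheses are known to give (ii). The first is positivity of the normal bundle, as in the works of Griffiths \cite{Gr} and Commichau--Grauert \cite{CG}; see \cite{St} for singular spaces. When $A$ is a curve, it forces the normal bundle to be ample. The second is the existence of enough deformations of $A$, introduced by Hirschowitz \cite{Hi}. The results on convergence for semipositive normal bundles, beyond the positive case, are of this second kind. Hwang \cite{Hw24} proved (ii) for general rational curves of Goursat type, and conjectured it for general members of all bracket-generating families of rational curves. Hong and Hwang \cite{HH} proved it for general members of bracket-generating families under two immersivity conditions. Both papers construct an absolute parallelism from the universal family.

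The natural notion of semipositivity for a vector bundle is nefness, and a nef bundle need not have any section. On a curve of genus at least two, an example is the sum of a non-effective line bundle of degree one and a nontrivial line bundle of degree zero. A curve with this normal bundle does not move, and neither kind of hypothesis holds. Our goal is a convergence theorem for arbitrary nef normal bundles. Products $Y\times\C$ with $A \subset Y$ show that flat normal directions have to be taken into account, so we make the following definition.

\begin{definition}\label{d.flat}
A vector bundle on $A$ is {\em numerically flat} if it has a filtration by subbundles with Hermitian flat quotients. For K\"ahler $A$, this means that the bundle and its dual are nef (Theorem 1.18 of \cite{DPS}). A formal submanifold is {\em flat along} $A$ if its normal bundle in $X$, restricted to $A$, is numerically flat. In particular, $X$ itself is flat along $A$.

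The dual of a vector bundle $V$ on a connected manifold is {\em pseudoeffective} if the total space of $V$ carries a plurisubharmonic function $u\not\equiv-\infty$ with $u(\lambda v)=u(v)+\log|\lambda|$. This is the usual notion defined by the tautological line bundle.
\end{definition}

Our main result is the following.

\begin{theorem}\label{t.main}
Assume that $A$ is K\"ahler and $N_{A/X}$ is nef, or that $N_{A/X}$ is globally generated. Then among the formal submanifolds that are flat along $A$, there is one contained in all the others. We call it the {\em hull} of $A$ and denote it by $Y$. It has the following properties.
\begin{itemize}
\item[(i)] $Y$ is convergent. If $X$ is projective, then the Zariski closure of $Y$ has the same dimension as $Y$.
\item[(ii)] $A\subset Y$ has the convergence property.
\item[(iii)] If $A\subset X$ does not have the convergence property, then $Y\neq X$ and $N^*_{Y/X}$ is pseudoeffective on a neighborhood of $A$ in $Y$. If furthermore $Y$ is a hypersurface, then $N_{Y/X}$ is Hermitian flat on a neighborhood of $A$ in $Y$.
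\end{itemize}
\end{theorem}

Since the hull is determined by the formal neighborhood, every formal isomorphism restricts to a biholomorphic map between the hulls. In particular, we have the following.

\begin{corollary}\label{c.main}
In Theorem \ref{t.main}, either $A\subset X$ satisfies the formal principle with convergence, or $A$ lies in a germ of a submanifold $Y\subsetneq X$ such that $N_{Y/X}|_A$ is numerically flat.
\end{corollary}

This concerns the given submanifold, rather than a general deformation of it. For curves, the next result says that the condition $Y=X$ is open and dense with respect to finite-order neighborhoods.

\begin{theorem}\label{t.generic}
Let $C\subset X$ be a smooth connected compact curve whose normal bundle is nef and has positive degree.
\begin{itemize}
\item[(i)] If the hull of $C$ is $X$, there is a $k \geq 1$ such that the hull of $C\subset X'$ is $X'$ whenever $(C/X')_k\cong(C/X)_k$.
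\item[(ii)] For every $k \geq 1$, there is an embedding $C\subset X'$ with $(C/X')_k\cong(C/X)_k$ whose hull is $X'$.
\end{itemize}
\end{theorem}

For rational curves in threefolds, Theorem \ref{t.main} (iii) is optimal.

\begin{theorem}\label{t.threefold}
A smooth rational curve with nef normal bundle in a threefold has the convergence property if and only if it does not lie on a germ of a smooth surface with trivial normal bundle.
\end{theorem}

The statement conjectured in \cite{Hw24} is a special case of Corollary \ref{c.main}; see Corollary \ref{c.Hwang}.

The proof of Theorem \ref{t.main} gives weights to the normal coordinates. This replaces the normal bundle by a nonlinear bundle with a $\C^*$-action, which can be positive in a suitable sense when the normal bundle is not. We call such a bundle {\em concave} (Definition \ref{d.weight}). There are two main steps.
\begin{itemize}
\item[({\bf R})] Rescaling the partial sums of a divergent series produces a homogeneous plurisubharmonic function on the weighted normal bundle. So concavity implies convergence (Theorem \ref{t.converge}).
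\item[({\bf O})] When a flat direction is obstructed at order $m$, giving it the weight $m$ preserves concavity (Proposition \ref{p.affine}).
\end{itemize}
Step ({\bf R}) assumes nothing about the normal bundle. It also shows that a formal map converging at one point of $A$ converges everywhere, and it applies to some curves whose normal bundles have very negative degree (Example \ref{e.negative}).

Several ingredients have antecedents. When all weights are one, ({\bf R}) is close in spirit to \cite{CG} and \cite{St}, and its normalization follows the idea of Zalcman's lemma \cite{Za}. Weighted normal bundles are studied in \cite{LM}. The obstruction classes in ({\bf O}) are analogous to those of Ueda \cite{Ue} and Koike \cite{Ko}. Step ({\bf O}) is a nonlinear version of Gieseker's theorem \cite{Gi} that, on a curve, a nonsplit extension of an ample bundle by the trivial line bundle is ample. The algebraicity in Theorem \ref{t.main} (i) comes from the counting argument of Hartshorne \cite{Ha} and Bost \cite{Bo}; see also \cite{Ch}.

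We do not claim that $Y=X$ is necessary for convergence, and we have no necessary and sufficient condition when the hull has codimension two or more.

\section{Concave weighted bundles}

We abbreviate plurisubharmonic to psh, and allow the constant $-\infty$. For standard facts on psh functions and pseudoconvex sets, we refer to \cite{Ho}.

Fix positive integers $d_1,\dots,d_r$. For $(t,w)\in\C^n\times\C^r$, $\lambda\in\C$ and $s>0$, put
$$\delta_\lambda(t,w)=(t,\lambda^{d_1}w_1,\dots,\lambda^{d_r}w_r),\qquad B_s=\{w \mid |w_\mu|<s^{d_\mu}\mbox{ for all }\mu\}.$$
A function $h$ is {\em homogeneous of weight} $l$ if $h\circ\delta_\lambda=\lambda^lh$. The symbol $O[l]$ stands for a power series in $w$, with coefficients holomorphic in $t$, all of whose terms have weight at least $l$.

\begin{definition}\label{d.weight}
Let $S$ be a connected submanifold of a complex manifold $Y$.
\begin{itemize}
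\item[(i)] A {\em weighting} of $Y$ along $S$ is a collection of charts $(t_i,w_i)$, in which $S=\{w_i=0\}$ and which cut out a covering of $S$ by coordinate balls $U_i$, such that
\begin{equation}\label{e.weight}
t_j=\tau_{ji}(t_i)+O[1],\qquad w_{j,\mu}=p_{ji,\mu}(t_i,w_i)+O[d_\mu+1],
\end{equation}
where $p_{ji,\mu}$ is homogeneous of weight $d_\mu$.
\item[(ii)] The maps $(\tau_{ji},p_{ji})$ glue the manifolds $W_i=U_i\times\C^r$ to a manifold $W\to S$, the {\em weighted normal bundle}. Any manifold glued by maps of this kind is a {\em weighted bundle}. It carries the maps $\delta_\lambda$ and contains $S$ as the zero section. Let $\sO_l(W)$ be the vector bundle on $S$ of homogeneous polynomials of weight $l$ on the fibers.
\item[(iii)] A subset of $W$ is {\em balanced} if it contains the disc $D_p=\{\delta_\lambda p\mid |\lambda|\le1\}$ for each of its points $p$.
\item[(iv)] A {\em gauge} on $W$ is a psh function $u\not\equiv-\infty$ with $u\circ\delta_\lambda=u+\log|\lambda|$. We say that $W$, or the weighting, is {\em concave} if there is no gauge on $W$.
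\end{itemize}
\end{definition}

A vector bundle is a weighted bundle with all weights one, and it is concave when its dual is not pseudoeffective. The bundle with $r=0$ is concave. If $\Phi$ is a transition map (\ref{e.weight}), then $\delta_s^{-1}\Phi\delta_s$ tends to $(\tau_{ji},p_{ji})$ locally uniformly as $s\to0$.

When the base is $A$, we use finitely many charts and fix open sets $V_i\Subset U_i$ which still cover $A$. The covering $\{U_i\}$ computes the cohomology of vector bundles on $A$.

\begin{lemma}\label{l.limit}
Let $W \to S$ be a weighted bundle.
\begin{itemize}
\item[(i)] For a sequence of pseudoconvex open sets $\Omega^\nu\subset W_i$, let $\lim\Omega^\nu$ be the set of points $p$ such that a fixed neighborhood of $D_p$ lies in $\Omega^\nu$ for all large $\nu$. This set is open, balanced and pseudoconvex. Each of its compact subsets lies in $\Omega^\nu$ for large $\nu$.
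\item[(ii)] A balanced, locally pseudoconvex open set $\Omega\subset W$ containing $S$ is either $W$, or $\{u<0\}$ for a gauge $u$. In particular, $\Omega=W$ if $W$ is concave.
\end{itemize}
\end{lemma}

\begin{proof}
Pseudoconvexity is preserved by increasing unions, interiors of intersections, and inverse images under holomorphic self-maps of $W_i$. Put $\Omega'=\bigcup_{\nu_0}{\rm int}\bigcap_{\nu\ge\nu_0}\Omega^\nu$. Then $\lim\Omega^\nu$ is the open set $\bigcap_{|\lambda|\le1}\delta_\lambda^{-1}\Omega'$, which gives (i).

For (ii), the set $\{(p,\lambda)\in W_i\times\C\mid\delta_\lambda p\in\Omega\}$ is a pseudoconvex Hartogs domain $\{|\lambda|<e^{-u(p)}\}$. So $u$ is psh, and it has the required homogeneity.
\end{proof}

\begin{lemma}\label{l.vanish}
Let $W\to A$ be concave.
\begin{itemize}
\item[(i)] Every psh function on $W$ is constant.
\item[(ii)] $H^0(A,\sO_l(W)\otimes Q)=0$ if $l\ge1$ and $Q$ is numerically flat.
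\item[(iii)] For each vector bundle $E$ on $A$, there is a $c>0$ such that $H^0(A,\sO_l(W)\otimes E^{\otimes k})=0$ whenever $k\ge1$ and $l>ck$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\phi$ is psh and $b>\max_A\phi$, then $\{p\mid D_p\subset\{\phi<b\}\}$ is $W$ by Lemma \ref{l.limit}. So $\phi$ attains its maximum, which proves (i). In (ii) we may assume that $Q$ is Hermitian flat. Then a nonzero section $F$ would give the gauge $\frac1l\log|F|$.

If (iii) fails, there are nonzero sections $F^\nu$ with $l_\nu/k_\nu\to\infty$. Trivialize $E$ on each $U_i$, and normalize the local expressions so that $\max_i\max_{\overline V_i\times\overline B_1}|F^\nu_i|=1$. The set $\Omega_i=\lim\{|F_i^\nu|<1\}$ contains $V_i\times B_1$. If $p\in\Omega_i$, then $\delta_\lambda p\in\Omega_i$ for some $\lambda>1$, so $|F^\nu_i|\le\lambda^{-l_\nu}$ near $D_p$ for large $\nu$. Since $|F^\nu_j|\le C^{k_\nu}|F^\nu_i|$ locally on overlaps, the sets $\Omega_i$ agree on overlaps. Hence $\Omega_i=W_i$, contradicting the normalization.
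\end{proof}

The next lemma is a maximum principle for functions that patch only approximately.

\begin{lemma}\label{l.max}
Let $W\to A$ be concave and let $m>0$. Let $\phi_i$ be psh functions on $W_i$ such that, for all $i$ and $j$,
$$\phi_j\circ\delta_s\le\phi_i\circ\delta_s+O(s^m)\quad\mbox{as }s\to0,$$
locally uniformly on $W_i\cap W_j$. Then the $\phi_i$ have a common constant value $c\in[-\infty,\infty)$ on $A$, and $\phi_i\circ\delta_s\le c+O(s^m)$ locally uniformly on $W_i$. In particular, $\phi_i\equiv-\infty$ if $c=-\infty$.
\end{lemma}

\begin{proof}
The restrictions to $A$ patch to a psh function, which is a constant $c$. Put $\Lambda(s)=\max_i\max_{\overline V_i\times\overline B_s}\phi_i$. It tends to $c$ as $s\to0$. We may assume that some $\phi_i$ is not identically $-\infty$, so that $\Lambda(s)$ is finite.

We claim that $\Lambda(2s)-\Lambda(s)=O(s^m)$. Otherwise there are $s_\nu\to0$ such that $e_\nu=\Lambda(2s_\nu)-\Lambda(s_\nu)$ satisfies $e_\nu/s_\nu^m\to\infty$. The balanced pseudoconvex sets
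$$\Omega_i=\bigcup_{0<\theta<1}\lim\,\{\phi_i\circ\delta_{s_\nu}<\Lambda(s_\nu)+\theta e_\nu\}$$
contain $V_i\times B_1$. They agree on overlaps, because $s_\nu^m=o(e_\nu)$. Thus $\Omega_i=W_i$. By compactness of $\overline V_i\times\overline B_2$, there is a $\theta<1$ with $\Lambda(2s_\nu)\le\Lambda(s_\nu)+\theta e_\nu$ for large $\nu$, a contradiction.

Summing the claim over $s/2,s/4,\dots$ gives $\Lambda(s)\le c+O(s^m)$. Since the $V_i$ cover $A$, the hypothesis extends this bound to all compact subsets of each $W_j$.
\end{proof}

The assumptions of Theorem \ref{t.main} are used only through the following decomposition.

\begin{proposition}\label{p.split}
Let $N$ be a vector bundle on $A$. Assume that $A$ is K\"ahler and $N$ is nef, or that $N$ is globally generated. Then $N$ has a concave subbundle $N^+$ with $N/N^+$ numerically flat.
\end{proposition}

\begin{proof}
Suppose that $N$ has a gauge $u$. By induction on the rank, it suffices to find a nonzero numerically flat quotient of $N$ whose kernel satisfies the same assumption as $N$.

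Let $N$ be globally generated. For $\sigma\in H^0(A,N)$, the function $u\circ\sigma$ is constant. Its value does not change if we add to $\sigma$ a section having a zero. As $u\not\equiv-\infty$, the sections having a zero span a proper subspace $K\subset H^0(A,N)$. This gives a split surjection from $N$ to the trivial bundle with fiber $H^0(A,N)/K$, as required.

Let $N$ be nef, and fix a K\"ahler metric. Suppose that all nonzero torsion-free quotients of $N$ have positive degree. By Theorem 1.4 of \cite{LZZ}, this is equivalent to the existence of a Hermitian metric on $N$ with positive definite mean curvature. Let $u-\log|\cdot|$ attain its maximum $b$ at a nonzero vector $e\in N_x$. Choose a local holomorphic section $\sigma$ with $\sigma(x)=e$ and $\nabla\sigma(x)=0$. Then $b+\log|\sigma|$ has negative Laplacian at $x$ and touches the psh function $u\circ\sigma$ from above. This is impossible.

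So there is a saturated subsheaf $\sF\subset N^*$ of rank $k>0$ and degree at least zero. We now argue as in the proof of Theorem 1.18 of \cite{DPS}. The line bundle $(\det\sF)^{-1}$ is generically a quotient of the nef bundle $\wedge^kN$, hence pseudoeffective. Its degree is not positive, so it is Hermitian flat. A nonzero section of the dual of a nef bundle has no zeros (Proposition 1.16 of \cite{DPS}). Thus $\det\sF\to\wedge^kN^*$ has no zeros, and $\sF$ is a subbundle (Lemma 1.20 there). The quotient $\sF^*$ of $N$ is nef with flat determinant, hence numerically flat. Its kernel is nef by Proposition 1.15 of \cite{DPS}.
\end{proof}

\section{Convergence of formal submanifolds}

Let $S\subset X$ be a connected submanifold, not necessarily compact, and let $\sY$ be a formal submanifold along $S$. By a {\em weighting of} $\sY$ we mean charts $(t_i,w_i,z_i)$ of $X$, with $S=\{w_i=z_i=0\}$, such that
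\begin{itemize}
\item $\sY$ is the graph $z_i=g_i(t_i,w_i)$ of a formal series in $w_i$ with coefficients holomorphic on $U_i$; and
\item the formal transition maps between the coordinates $(t_i,w_i)$ of $\sY$ have the form (\ref{e.weight}).
\end{itemize}
The weighted normal bundle $W\to S$ is defined as before. Every $\sY$ has a weighting with all weights one. We say that $\sY$ {\em converges at} $x\in U_i$ if the Taylor series of $g_i$ at $x$ converges. This is an open condition on $x$, and $\sY$ is convergent if it holds at all points.

\begin{proposition}\label{p.rescale}
Let $\sY$ have a weighting. Let $V$ be the union of open sets $V_i\Subset U_i$, for $i$ in a finite set $I$ of indices. If $\sY$ diverges at some point of $V$, there is a balanced, locally pseudoconvex open set $\Omega\subset W$ such that
\begin{itemize}
\item[(a)] $\Omega$ contains $V$;
\item[(b)] $\Omega$ does not contain $W|_{\overline V}$;
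\item[(c)] $\Omega$ contains the fiber over each point where $\sY$ converges.
\end{itemize}
\end{proposition}

\begin{proof}
Fix an integer $M$ larger than all the weights. Subtracting a polynomial in $w_i$ from $z_i$, we may assume that $g_i=\sum_{l>M}g_{i,l}$, with $g_{i,l}$ homogeneous of weight $l$. Give the variables $z$ the weight $M$. The transition maps of $X$ preserve $\sY$, so they have the form
$$t_j=\tau_{ji}(t_i)+O[1],\quad w_{j,\mu}=p_{ji,\mu}(t_i,w_i)+O[d_\mu+1],\quad z_j=L_{ji}(t_i)z_i+O[M+1].$$
Conjugate them by $(t,w,z)\mapsto(\delta_s(t,w),s^Mz)$. The resulting maps $\Phi^s_{ji}$ tend locally uniformly to $(\tau_{ji},p_{ji},L_{ji}z_i)$ as $s\to0$. They patch the formal graphs of $g_i^s=\sum_ls^{l-M}g_{i,l}$.

For large $k$, define $s_k>0$ by
\begin{equation}\label{e.normal}
\max_{i\in I}\ \max_{M<l\le k}\ \max_{\overline V_i\times\overline B_1}|s_k^{l-M}g_{i,l}|=1.
\end{equation}
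The sequence $s_k$ is nonincreasing. If it had a positive limit, $\sY$ would converge at every point of $V$. So $s_k\to0$. For every index $i$, put
$$G^k_{i,l}=s_k^{l-M}g_{i,l},\qquad G_i^k=\sum_{M<l\le k}G^k_{i,l},\qquad \Omega_i=\lim_k\Big\{\max_{M<l\le k}|G^k_{i,l}|<1\Big\}.$$
Near a point of $\Omega_i$, homogeneity gives $|G^k_{i,l}|\le\lambda^{-l}$ for some $\lambda>1$, all large $k$ and all $l \leq k$. Also $G^k_{i,l}\to0$ for each fixed $l$. Hence $G_i^k\to0$ locally uniformly on $\Omega_i$.

We show that the sets $\Omega_i$ agree on overlaps. Let $p\in\Omega_i\cap W_j$, and choose a balanced open neighborhood $\Sigma\Subset\Omega_i\cap W_j$ of $D_p$. Write
$$\Phi^{s_k}_{ji}\big(t,w,G_i^k(t,w)\big)=\big(\psi^k(t,w),\eta^k(t,w)\big).$$
Near $\overline\Sigma$, the maps $\eta^k$ tend uniformly to $0$, and the maps $\psi^k$ tend uniformly to the biholomorphic map $\psi=(\tau_{ji},p_{ji})$. Moreover, $\psi^k=\psi$ on the zero section. So for large $k$, the map $H^k=\eta^k\circ(\psi^k)^{-1}$ is holomorphic on $\psi(\Sigma)$, and it tends uniformly to $0$.

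Since $G_i^k=g_i^{s_k}+O[k+1]$ and the formal graphs patch, we have $\eta^k=g_j^{s_k}\circ\psi^k+O[k+1]$. The map $\psi^k$ has the form (\ref{e.weight}), so it preserves weights. Therefore $H^k=g_j^{s_k}+O[k+1]$. As $\psi(\Sigma)$ is balanced, Cauchy's formula gives
$$G^k_{j,l}=\frac1{2\pi}\int_0^{2\pi}H^k\circ\delta_{e^{{\rm i}\theta}}\;e^{-{\rm i}l\theta}\,{\rm d}\theta\quad\mbox{on }\psi(\Sigma),\qquad M<l\le k.$$
Thus $\max_l|G^k_{j,l}|\to0$ uniformly on $\psi(\Sigma)$, and $p\in\Omega_j$.

Let $\Omega$ be the union of the $\Omega_i$. Both (a) and (b) follow from (\ref{e.normal}). If $\sY$ converges at $x\in U_i$, then $|g_{i,l}|\le R^l$ on $U'\times B_1$ for some $R$ and some neighborhood $U'$ of $x$. On $U'\times B_\rho$ this gives $|G^k_{i,l}|\le s_k(R\rho)^{M+1}$ as soon as $s_kR\rho\le1$. This proves (c).
\end{proof}

\begin{theorem}\label{t.converge}
Let $A\subset X$ have arbitrary normal bundle.
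\begin{itemize}
\item[(i)] A formal submanifold $\sY$ with a concave weighting is convergent. If $X$ is projective, its Zariski closure has dimension $\dim\sY$.
\item[(ii)] If $X$ has a concave weighting along $A$, then $A\subset X$ has the convergence property.
\item[(iii)] A formal submanifold or a formal map which converges at one point of $A$ is convergent.
\end{itemize}
\end{theorem}

\begin{proof}
If $\sY$ diverges somewhere, Proposition \ref{p.rescale} with $V=A$ and Lemma \ref{l.limit} give a gauge $u$ with $\Omega=\{u<0\}$. This proves the convergence in (i). By (c), the gauge is $-\infty$ over the open set where $\sY$ converges, so this set is empty. This proves (iii) for formal submanifolds.

The graph of a formal map $f:(A/X)_\infty\to Z$ is a formal submanifold of $X\times Z$ along the graph of $f|_A$. It inherits any weighting of $X$, with the same weighted normal bundle. This gives (ii) and the rest of (iii).

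Finally, let $L$ be a very ample line bundle on $X$. Filtering sections by weight and using Lemma \ref{l.vanish} (iii), we get
$$h^0(\sY,L^k)\le\sum_{l\le ck}h^0(A,\sO_l(W)\otimes L^k)\le\sum_{e\le ck}h^0(A,{\rm Sym}^eE\otimes L^k).$$
Here $E$ is the conormal bundle of $A$ in $W$, and the second inequality comes from the filtration by ordinary degree. For some $b > 0$, the rank $r$ bundle $E$ is a subsheaf of $(L^b|_A)^{\oplus r}$. So the last sum is $O(k^{r+\dim A})=O(k^{\dim\sY})$. This bounds the Hilbert function of the Zariski closure of $\sY$ and completes the proof.
\end{proof}

\section{Affine bundles over concave weighted bundles}

Let $W\to A$ be a weighted bundle, let $Q$ be a vector bundle of rank $q$ on $A$ with transition matrices $T_{ji}$, and let $m\ge1$. A class $\alpha\in H^1(A,\sO_m(W)\otimes Q)$ with cocycle $(a_{ji})$ defines an affine bundle $P(\alpha)\to W$. It is glued from the manifolds $W_i\times\C^q$ by
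$$z_j=T_{ji}z_i+a_{ji}(y),\qquad y\in W_i\cap W_j.$$
It is a weighted bundle on $A$, with $\delta_\lambda(y,z)=(\delta_\lambda y,\lambda^mz)$. Its restriction to $A\subset W$ is $Q$.

\begin{proposition}\label{p.affine}
Assume that $W$ is concave and that $Q$ comes from an irreducible unitary representation of $\pi_1(A)$. If $\alpha\ne0$, then $P(\alpha)$ is concave.
\end{proposition}

\begin{proof}
We take the $T_{ji}$ to be locally constant and unitary. Assume that $u$ is a gauge on $P(\alpha)$, with local expressions $u_i(y,z)$. We shall construct a cochain with coboundary $(a_{ji})$.

\smallskip
{\em Step 1: $u$ is not identically $-\infty$ on $Q$.}
The function $\phi_i(y)=\max_{|z|\le1}u_i(y,z)$ is psh and invariant under $\delta_{e^{{\rm i}\theta}}$. So $\phi_i(\delta_sy)$ is nondecreasing in $s>0$. For $R\ge1$, homogeneity gives
$$\max_{|z|\le R}u_i(y,z)=\tfrac1m\log R+\phi_i(\delta_{R^{-1/m}}y)\le\tfrac1m\log R+\phi_i(y).$$
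Taking $R=1+|a_{ji}(y)|$, we get $\phi_j\le\phi_i+\frac1m|a_{ji}|$. If $u\equiv-\infty$ on $Q$, then Lemma \ref{l.max} gives $\phi_i\equiv-\infty$, which is absurd.

\smallskip
{\em Step 2: regularization.}
Let $v$ be the convolution of $\max(u,0)$, in the variables $z$, with a smooth compactly supported radial probability density. It is a well-defined psh function on $P(\alpha)$ with $v\ge\max(u,0)$. It is invariant under $\delta_{e^{{\rm i}\theta}}$, smooth in $z$, and of at most logarithmic growth in $z$, locally uniformly in $y$.

The closure of a leaf of the flat bundle $Q$ is compact, and every leaf in this closure is dense in it. By the maximum principle and upper semicontinuity, $v$ is constant on the closure. So the restriction of $v_i$ to $U_i\times\C^q$ is a function $v_i^0(z)$ of $z$ alone, and $v_j^0(T_{ji}z)=v_i^0(z)$. The function $v^0_i$ is smooth, psh and invariant under $z\mapsto e^{{\rm i}\theta}z$. It is unbounded by Step 1, so it is not pluriharmonic.

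We claim that, locally uniformly in $(y,z)$,
\begin{equation}\label{e.upper}
v_i(\delta_sy,z)\le v_i^0(z)+O(s^m).
\end{equation}
Fix $R>0$ and put
$$\Theta_i(y)=\sup_z\big(v_i(y,z)-v_i^0(z)-\max(|z|-R,0)\big).$$
By the logarithmic growth, the supremum is attained in a compact set, locally independent of $y$. Hence $\Theta_i$ is psh. The terms subtracted from $v_i$ are locally Lipschitz and compatible with the $T_{ji}$, so $\Theta_j\le\Theta_i+C|a_{ji}|$ locally. Since $\Theta_i=0$ on $A$, Lemma \ref{l.max} gives (\ref{e.upper}) for $|z|\le R$.

The mean value of $v_i(\delta_s(t,w),z)-v_i^0(z)$ over $w\in B_\rho$ is nonnegative. Together with (\ref{e.upper}), this shows that
\begin{equation}\label{e.L1}
v_i(\delta_sy,z)-v_i^0(z)=O(s^m)\quad\mbox{in }L^1_{\rm loc}(W_i\times\C^q).
\end{equation}

\smallskip
{\em Step 3: passing to the limit.}
Choose $\chi_0(z)=h(|z|^2)$, where $h\ge0$ is smooth, nonincreasing and compactly supported on $[0,\infty)$. We require $\chi_0$ to be positive on a ball centered at $0$ on which $v_i^0$ is not pluriharmonic. Put $\chi(z)=-h'(|z|^2)\ge0$, so that $z_\beta\chi=-\p\chi_0/\p\bar z_\beta$. For a function $\kappa$ in the span of $\chi$, $z_\beta\chi$ and $\bar z_\beta\chi$, define
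$$f_i^s[\kappa](y)=s^{-m}\int\big(v_i(\delta_sy,z)-v_i^0(z)\big)\kappa(z)\,{\rm d}z,$$
where ${\rm d}z$ is the Lebesgue measure. For $\kappa\ge0$ these functions are psh, and bounded in $L^1_{\rm loc}$ by (\ref{e.L1}). The span has a basis consisting of nonnegative functions. By the compactness theorem for psh functions, there is a sequence $s\to0$ along which every $f_i^s[\kappa]$ converges in $L^1_{\rm loc}$. The limit $f_i[\kappa]$ is psh when $\kappa\ge0$.

On an overlap, write $T=T_{ji}$ and $a=a_{ji}(y)$. A change of variables gives
$$f_j^s[\kappa]-f_i^s[\kappa\circ T]=\int v_j(\delta_sy,z)\,\frac{\kappa(z)-\kappa(z-s^ma)}{s^m}\,{\rm d}z.$$
Let $\p_a=\sum_\gamma(a_\gamma\,\p/\p z_\gamma+\bar a_\gamma\,\p/\p\bar z_\gamma)$. By (\ref{e.L1}), we obtain in the limit
\begin{equation}\label{e.jump}
f_j[\kappa]-f_i[\kappa\circ T]=\int v_j^0\;\p_a\kappa\,{\rm d}z.
\end{equation}

\smallskip
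{\em Step 4: the cochain.}
For $\kappa=\chi$, the integrand in (\ref{e.jump}) is odd. So the $f_i[\chi]$ patch to a psh function on $W$, which is constant by Lemma \ref{l.vanish} (i). If $\ell$ is a small real linear form on $\C^q$, the psh functions $f_i[(1+\ell)\chi]$ and $f_i[(1-\ell)\chi]$ have constant sum. Thus both are pluriharmonic, and so is
$$b_i:=f_i[z\chi]:W_i\to\C^q.$$
The invariance of $v$ gives $b_i\circ\delta_{e^{{\rm i}\theta}}=e^{{\rm i}m\theta}b_i$. Write $b_i$ as the sum of a holomorphic and an antiholomorphic map, and expand both by weights. Since $m>0$, we see that $b_i$ is holomorphic and homogeneous of weight $m$.

Apply (\ref{e.jump}) to $\kappa=z\chi$ and integrate by parts twice. The terms with $\bar a$ vanish by the circle invariance of $v_j^0$. The result is
$$b_j-T_{ji}b_i=-H_ja_{ji},\qquad (H_j)_{\beta\gamma}=\int\chi_0\,\frac{\p^2v_j^0}{\p\bar z_\beta\,\p z_\gamma}\,{\rm d}z.$$
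The constant matrices $H_j$ are positive semidefinite, nonzero, and satisfy $H_jT_{ji}=T_{ji}H_i$. By Schur's lemma they all equal one positive scalar. Hence $\alpha=0$, a contradiction.
\end{proof}

\begin{corollary}\label{c.affine}
Let $W$ be concave with all weights less than $m$, and let $Q$ be numerically flat. Assume that $\alpha$ has nonzero image under every surjection $Q\to R\ne0$ for which $R$ and the kernel are numerically flat. Then $P(\alpha)$ is concave.
\end{corollary}

\begin{proof}
We use induction on the rank of $Q$, the case of rank zero being trivial. Choose an irreducible Hermitian flat subbundle $Q_1\subset Q$ with $Q/Q_1$ numerically flat. The image $\bar\alpha$ of $\alpha$ for $Q/Q_1$ satisfies the same assumption, so $P(\bar\alpha)$ is concave. The map $P(\alpha)\to P(\bar\alpha)$ is the affine bundle defined by a class in $H^1(A,\sO_m(P(\bar\alpha))\otimes Q_1)$. By Proposition \ref{p.affine}, it suffices to show that this class is nonzero.

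If it vanishes, there is a map $P(\alpha)\to Q_1$ of weight $m$ commuting with translations by $Q_1$. Locally it has the form $\ell(z_i)+b_i(y)$, where $\ell:Q\to Q_1$ is a retraction. Comparing charts gives $\ell_*\alpha=0$. The kernel of $\ell$ is isomorphic to $Q/Q_1$, so this contradicts the assumption.
\end{proof}

\section{Construction of the hull}\label{s.hull}

In this section we work under the assumptions of Theorem \ref{t.main}.

\begin{definition}\label{d.atlas}
An {\em atlas of order} $m$ is a weighting of $X$ along $A$, with charts $(t_i,w_i,z_i)$, in which the variables $w$ have weights less than $m$ and the variables $z$ have weight $m$. The leading terms of the transition maps for $(t,w)$ do not involve $z$, and define a weighted bundle $W$. The remaining transition maps are
$$z_j=L_{ji}(t_i)z_i+a_{ji}(t_i,w_i)+O[m+1],$$
with $a_{ji}$ homogeneous of weight $m$. They define a vector bundle $Q$ and an {\em obstruction class} $\alpha\in H^1(A,\sO_m(W)\otimes Q)$. The atlas is {\em good} if $W$ is concave and $Q$ is numerically flat.
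\end{definition}

\begin{lemma}\label{l.step}
A good atlas of order $m$ gives rise to a good atlas of order $m+1$ on the same covering. If $\alpha\ne0$, the number of variables $w$ increases. If $\alpha=0$, then $W$ and $Q$ are unchanged, and the only change of coordinates is the addition of a homogeneous polynomial $b_i(t_i,w_i)$ of weight $m$ to $z_i$.
\end{lemma}

\begin{proof}
Consider the subbundles $Q'\subset Q$ such that $Q'$ and $Q/Q'$ are numerically flat and $\alpha$ is the image of a class $\alpha'\in H^1(A,\sO_m(W)\otimes Q')$. One of them is $Q$. Choose one of minimal rank; it is zero exactly when $\alpha=0$. By minimality, $\alpha'$ satisfies the assumption of Corollary \ref{c.affine}. So $P(\alpha')$ is concave.

Make a linear change of the $z_i$ so that $z=(z',z'')$ and $Q'=\{z''=0\}$. No change is needed if $Q'=0$. After adding polynomials of weight $m$ to the $z_i$, we have
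$$z'_j=L'_{ji}z'_i+C_{ji}z''_i+a'_{ji}+O[m+1],\qquad z''_j=L''_{ji}z''_i+O[m+1],$$
where $(a'_{ji})$ represents $\alpha'$. Adjoin $z'$ to the variables $w$, and raise the weight of $z''$ to $m+1$. This is an atlas of order $m+1$, whose bundles are $P(\alpha')$ and $Q/Q'$.
\end{proof}

\begin{lemma}\label{l.minimal}
A formal submanifold $\sY$ with a concave weighting is contained in every formal submanifold $\sZ$ that is flat along $A$.
\end{lemma}

\begin{proof}
Otherwise the ideal $\sI_\sZ$ has nonzero restriction to $\sY$. Let $l\ge1$ be the smallest weight occurring in this restriction. Taking terms of weight $l$ gives a nonzero homomorphism from $\sI_\sZ/\sI_A\sI_\sZ=N^*_{\sZ/X}|_A$ to $\sO_l(W)$. This contradicts Lemma \ref{l.vanish} (ii).
\end{proof}

\begin{proposition}\label{p.hull}
The hull $Y$ exists and has a concave weighting. If $X$ has a good atlas with nonzero obstruction class, then $\dim Y$ is larger than the dimension of the total space $W$ of that atlas.
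\end{proposition}

\begin{proof}
Take $N^+\subset N_{A/X}$ from Proposition \ref{p.split}, and charts in which $N^+$ is defined by ${\rm d}z_i=0$. With weight one for $w$ and weight two for $z$, they form a good atlas of order $2$.

Starting from any good atlas, apply Lemma \ref{l.step} repeatedly. The number of variables $w$ is bounded, so the obstruction classes vanish from some order $m_0$ on. The subsequent changes of coordinates have a formal limit
$$\hat z_i=z_i+\sum_{m\ge m_0}b_i^{(m)}(t_i,w_i).$$
The restriction of $\hat z_j$ to $\{\hat z_i=0\}$ is $O[m]$ for every $m$, hence zero. So the equations $\hat z_i=0$ define a formal submanifold $Y$. The coordinates $(t_i,w_i)$ give it a concave weighting, and its normal bundle along $A$ is the numerically flat bundle $Q$ of order $m_0$. By Lemma \ref{l.minimal}, it is the hull. The last assertion follows from Lemma \ref{l.step}.
\end{proof}

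\section{Convergence transversal to the hull}

Let $Y$ be a manifold with a concave weighting along $A$. After shrinking the $U_i$, choose $s_0>0$ so that the chart domains $Y_i=U_i\times B_{s_0}$ lie in any prescribed neighborhood of $A$ in $Y$.

\begin{lemma}\label{l.uniform}
There is an $s_1>0$ with the following property. Let $\Omega_i\subset Y_i$ be pseudoconvex open sets containing $U_i$. Assume that $\Omega_j$ contains each open subset of $\Omega_i\cap Y_j$ that is balanced in the $j$-th chart. Then $V_i\times B_{s_1}\subset\Omega_i$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise there are such systems $(\Omega_i^\nu)$ for which the positive numbers
$$\sigma_\nu=\sup\{s\mid V_i\times B_s\subset\Omega_i^\nu\mbox{ for all }i\}$$
tend to zero. The set $\Omega_i^\infty=\lim\delta_{\sigma_\nu}^{-1}\Omega_i^\nu\subset W_i$ contains $V_i\times B_1$. Let $\Sigma\Subset\Omega_i^\infty\cap W_j$ be balanced and open. The rescaled transition maps of $Y$ tend to those of $W$. So for large $\nu$ the set $\delta_{\sigma_\nu}\Sigma$, read in the $j$-th chart, lies in $\Omega_i^\nu \cap Y_j$, and hence in $\Omega_j^\nu$. Thus the $\Omega_i^\infty$ agree on overlaps, and concavity gives $\Omega_i^\infty=W_i$. Then $V_i\times B_{2\sigma_\nu}\subset\Omega_i^\nu$ for all $i$ and large $\nu$, a contradiction.
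\end{proof}

\begin{corollary}\label{c.uniform}
Each neighborhood $S$ of $A$ in $Y$ contains a connected neighborhood $S'$ of $A$ that lies in every locally pseudoconvex open subset of $S$ containing $A$. Every psh function on $S$ is constant on $S'$.
\end{corollary}

\begin{proof}
Choose $Y_i\subset S$ and put $S'=\bigcup_iV_i\times B_{s_1}$. The first assertion follows from Lemma \ref{l.uniform}. For the second, apply the first to the sets $\{\phi<b\}$ with $b>\max_A\phi$, and use the maximum principle.
\end{proof}

\begin{proposition}\label{p.transversal}
Let $A\subset Y\subset X$, where the submanifold $Y$ has a concave weighting along $A$. If some formal map $f:(A/X)_\infty\to Z$ diverges, then $N_{Y/X}$ has a gauge over a connected neighborhood of $A$ in $Y$.
\end{proposition}

\begin{proof}
We first extend $f$ to a formal map along a neighborhood of $A$ in $Y$. For each $l$, the $l$-jet of $f$ defines a formal map from $(A/Y)_\infty$ to the jet manifold $J^l(X,Z)$. It converges by Theorem \ref{t.converge} (ii). Choose the $Y_i$ so small that each lies in a chart of $X$, and that $f|_Y$ is holomorphic on their union and sends each of them into a chart of $Z$.

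In these charts, the $l$-jet is a finite collection $h_i$ of series in $w_i$. Let $\Omega_i\subset Y_i$ be the domain of convergence of its expansion into homogeneous terms. This is a pseudoconvex open set containing $U_i$. By the chain rule, $h_j$ is a polynomial in $h_i$ whose coefficients are holomorphic on $Y_i\cap Y_j$. So $h_j$ extends holomorphically to any open subset of $\Omega_i\cap Y_j$ which is balanced in the $j$-th chart, and its expansion converges there. By Lemma \ref{l.uniform}, the jets of all orders converge on the fixed sets $V_i\times B_{s_1}$. They agree on those components of the overlaps which meet $A$. Therefore $f$ extends to a formal map along a connected neighborhood $S$ of $A$ in $Y$.

Take $S'\subset S$ from Corollary \ref{c.uniform}. Apply Proposition \ref{p.rescale} to the graph of $f$ along $S$, with all weights one and with $A\subset V\Subset S'$. We get a balanced, locally pseudoconvex open set $\Omega\subset N_{Y/X}|_S$. Its intersection with the zero section is locally pseudoconvex in $S$ and contains $A$, so it contains $S'$. By (b), $\Omega$ does not contain $N_{Y/X}|_{S'}$. Now Lemma \ref{l.limit} (ii) gives a gauge over $S'$.
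\end{proof}

\begin{proposition}\label{p.line}
Let $Y$ have a concave weighting along $A$. Let $L$ be a line bundle on $Y$ which has a gauge over a connected neighborhood of $A$. If $L|_A$ is Hermitian flat, then $L$ is Hermitian flat near $A$.
\end{proposition}

\begin{proof}
Near $A$, choose fiber coordinates on $L$ with $z_j=T_{ji}e^{a_{ji}}z_i$, where the $T_{ji}$ are locally constant of modulus one and the $a_{ji}$ vanish on $A$. Write the gauge as $\log|z_i|+\phi_i$ with $\phi_i$ psh. Let $P\to Y$ be the affine bundle defined near $A$ by $\zeta_j=\zeta_i+a_{ji}$. It contains $A$ as $\{w_i=\zeta_i=0\}$. The functions $\phi_i+{\rm Re}\,\zeta_i$ patch to a psh function on $P$, which is not constant near $A$. By Corollary \ref{c.uniform}, $P$ has no concave weighting along $A$.

Suppose that, after adding polynomials in $w_i$ to the $\zeta_i$, the cocycle of $P$ is $O[m]$. This holds for $m=1$. Giving $\zeta$ the weight $m$, we get a weighting of $P$ with weighted normal bundle $P(\alpha)$, where $\alpha\in H^1(A,\sO_m(W))$ is the class of the leading term. Proposition \ref{p.affine} forces $\alpha=0$, so the cocycle can be made $O[m+1]$.

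In the limit we obtain a formal section of $P\to Y$, which converges by Theorem \ref{t.converge} (ii). Thus $a_{ji}=\sigma_j-\sigma_i$ with $\sigma_i$ holomorphic near $A$. The fiber coordinates $e^{-\sigma_i}z_i$ have the transition functions $T_{ji}$.
\end{proof}

\section{Proofs of Theorems \ref{t.main}, \ref{t.generic} and \ref{t.threefold}}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Proposition \ref{p.hull}, the hull exists and has a concave weighting. So (i) and (ii) follow from Theorem \ref{t.converge}. Assertion (iii) follows from (ii) and Propositions \ref{p.transversal} and \ref{p.line}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.generic}]
If the hull is $X$, then $X$ has a concave weighting. Let $k$ be its largest weight. Terms of order greater than $k$ along $C$ do not affect the leading terms in (\ref{e.weight}). So an isomorphism $(C/X')_k\cong(C/X)_k$ gives $X'$ a weighting with the same weighted normal bundle. Lemma \ref{l.minimal} then proves (i).

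For (ii), assume that $Y\ne X$. It suffices to increase the dimension of the hull without changing $(C/X)_k$. Let $W$ be the weighted normal bundle of $Y$ constructed in Section \ref{s.hull}, let $d$ be its largest weight, and put $Q=N_{Y/X}|_C$. Since $\deg N_{C/X}>0$, we have $N^+\ne0$. So $W$ has variables of weight one, and $F=\sO_m(W)\otimes Q$ is nonzero for all $m$. Since $Y$ is convergent, we can choose charts with $Y=\{z_i=0\}$. For every $m>d$, they form a good atlas of order $m$ with $a_{ji}=0$.

Fix a point $x\in C$ and one of these charts $(t,w,z)$ centered at $x$. By Lemma \ref{l.vanish} (iii), there is an $m>kd$ with $H^0(C,F(x))=0$. Let $e(w)$ be a nonzero vector of polynomials of weight $m$. Then the principal part $e(w)/t$ defines a nonzero class in $H^1(C,F)$. Cut a neighborhood of $C$ along $\{|t|=\varepsilon\}$, and glue it back by
$$(t,w,z)\mapsto(t,w,z+e(w)/t).$$
The resulting manifold $X'$ has the same $k$-th order neighborhood of $C$, because $e$ vanishes to order at least $m/d>k$. It has a good atlas of order $m$ with the same $W$ and $Q$, and with nonzero obstruction class. By Proposition \ref{p.hull}, its hull has dimension larger than $\dim Y$.
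\end{proof}

The converse direction in Theorem \ref{t.threefold} comes from Euler's divergent series.

\begin{lemma}\label{l.Euler}
If $A$ lies in a germ of a smooth hypersurface $H\subset X$ with trivial normal bundle, then $A\subset X$ does not have the convergence property.
\end{lemma}

\begin{proof}
Choose local equations $z_i$ of $H$ with $z_j/z_i=1$ on $H$. Then $c_{ji}=1/z_j-1/z_i$ is holomorphic. The series $E(z)=\sum_{n\ge0}(-1)^nn!\,z^{n+1}$ satisfies $-z^2E'=E-z$. Consequently,
$$\frac{\rm d}{{\rm d}x}\Big(e^{-x}E\Big(\frac z{1+xz}\Big)\Big)=-\frac{e^{-x}z}{1+xz}$$
as formal series in $z$. Integrating from $0$ to $c_{ji}$, we get
$$E(z_j)-e^{c_{ji}}E(z_i)=-e^{c_{ji}}\int_0^{c_{ji}}\frac{e^{-x}z_i}{1+xz_i}\,{\rm d}x=:h_{ji}.$$
The functions $h_{ji}$ are holomorphic near $A$. The maps $\xi_j=e^{c_{ji}}\xi_i+h_{ji}$ satisfy the cocycle condition, because they do so formally. They define a holomorphic affine bundle near $A$, of which $(E(z_i))$ is a divergent formal section.
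\end{proof}

\begin{proof}[Proof of Theorem \ref{t.threefold}]
One implication is Lemma \ref{l.Euler}. For the other, suppose that the curve $C$ does not have the convergence property. If $N_{C/X}$ is trivial, its deformations fiber a neighborhood of $C$ over a bidisc \cite{Kd}, and we take the inverse image of a line. Otherwise $N_{C/X}$ is not numerically flat, so the hull $Y$ is larger than $C$. By Theorem \ref{t.main} (iii), $Y$ is a surface whose normal bundle is Hermitian flat near $C$. This bundle is trivial near $C$, since $C$ has simply connected neighborhoods in $Y$.
\end{proof}

We now explain how the setting of \cite{Hw24} fits into ours. Let $\sK$ be a connected open set in the space of smooth rational curves with nef normal bundles in $X$. For $[C]\in\sK$, the sections of the maximal ample subbundle $N^+_{C/X}$ form a subspace of $T_{[C]}\sK=H^0(C,N_{C/X})$. These subspaces define a distribution $\sD$. The family $\sK$ is {\em bracket-generating} if the iterated brackets of $\sD$ span $T\sK$ at a general point.

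\begin{corollary}\label{c.Hwang}
A general member of a bracket-generating family of rational curves satisfies the formal principle with convergence.
\end{corollary}

\begin{proof}
Choose $[C]$ so that the splitting type of the normal bundle is constant near $[C]$ and the iterated brackets span $T_{[C]}\sK$. Suppose that the hull $Y$ of $C$ is not $X$. Then $N_{Y/X}|_C$ is trivial and $N_{C/Y}$ is nef. So the deformations of $C$ in $Y$ form a submanifold germ of $\sK$ of codimension $\dim X-\dim Y$. For each such deformation $C'$, the bundle $N_{Y/X}|_{C'}$ is still trivial, so $N^+_{C'/X}\subset N_{C'/Y}$. Thus $\sD$ and all its brackets are tangent to this proper submanifold, a contradiction.
\end{proof}

We end with an example showing that Theorem \ref{t.converge} reaches beyond nef normal bundles.

\begin{example}\label{e.negative}
Let $a,b\ge1$, and choose $m\ge2$ with $ma\ge b+2$. Two binary forms without common zeros give an exact sequence on $\BP^1$,
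$$0\to\sO(-b)\to V=\sO(1)\oplus\sO(ma-b-1)\stackrel{\pi}{\to}\sO(ma)\to0.$$
The threefold $P=\{(w,v)\in\sO(a)\times_{\BP^1}V\mid\pi(v)=w^m\}$ is a weighted bundle with weights $1$ and $m$. The projection $P\to V$ is the quotient by the maps $\delta_\lambda$ with $\lambda^m=1$. So if $u$ is a gauge on $P$, then $mu$ descends to a gauge on $V$. But $V$ has no gauge, because every vector of $V$ lies on a global section having a zero. Hence $P$ is concave.

It follows that the zero section of $P$ has the convergence property, and so does every embedding of $\BP^1$ with the same $m$-th order neighborhood. The normal bundle is $\sO(a)\oplus\sO(-b)$, where $b$ can be arbitrarily large compared with $a$.
\end{example}

\end{document}
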